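\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\usepackage[textwidth=15cm]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\Gm}{\mathbb{G}_{\rm m}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\ns}[1]{{}^{*}{#1}}

\begin{document}

\title[On sparse numbers]{On sparse numbers, integral points and an
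  arithmetic version of the toric Bertini theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Fuchs, Mantova and Zannier proved that a polynomial root of a monic
  equation with fewnomial coefficients is again a fewnomial. They deduced
  a description of the integral points on finite covers of tori over
  $\mathbb{C}[x,x^{-1}]$. Their motivation came partly from equations in
  which $x$ is replaced by a number, and which remained out of reach.

  We prove the arithmetic theorem. For any finite cover $W\to\Gm^l$ over a
  number field $K$ and any subgroup $\Gamma\subset K^*$ of rank one, the
  $K$-points of $W$ above $\Gamma^l$ are parametrized by finitely many maps
  from tori. This establishes the Lang--Vojta conjecture for such covers,
  in every dimension, over $\Z[1/p]$ and over all rings of $S$-integers of
  unit rank one. It also solves the problem of Ghioca and Scanlon on
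  $f(y)=c_1p^{a_1}+\dots+c_lp^{a_l}$, for all $f$ and all $l$.

  We further obtain Hilbert irreducibility at all points
  $(b^{a_1},\dots,b^{a_l})$ whose exponents avoid finitely many
  hyperplanes, and partial results for groups of higher rank. In
  non-standard terms, the sparse numbers form an integrally closed subring
  of $\ns K$.
\end{abstract}

\maketitle

\section{Introduction}

Our subject is the arithmetic of \emph{sparse numbers}: sums of boundedly
many powers of a fixed base $b$, with no restriction on the exponents.

When the base is an indeterminate one speaks of \emph{fewnomials}, and their
algebra is well understood. \textsc{P.\ Erd\H{o}s} and \textsc{A.\ R\'enyi}
conjectured that a polynomial with a sparse square is sparse. This was proved
by \textsc{A.\ Schinzel} \cite{Sch} and extended to compositions by
\textsc{U.\ Zannier} \cite{Z08}. Finally \textsc{C.\ Fuchs},
\textsc{V.\ Mantova} and Zannier \cite{FMZ} showed that a polynomial root of
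any monic equation with fewnomial coefficients is a fewnomial.

One of the motivations given in \cite{FMZ} is a question of
\textsc{D.\ Ghioca} and \textsc{T.\ Scanlon}, which arose from the dynamical
Mordell--Lang problem in characteristic $p$. It asks for the solutions of
\begin{equation}\label{eq:GS}
  f(y)=c_1b^{a_1}+\dots+c_lb^{a_l}
\end{equation}
in $y,a_1,\dots,a_l$, where the polynomial $f$, the constants $c_i$ and the
base $b=p$ are given. Identities between fewnomials produce solutions upon
substituting $b$ for the variable, and \cite{Z08,FMZ} describe these
identities. The Diophantine problem is whether they account for all but
finitely many solutions.

For $l=1$ this follows from Siegel's theorem. For larger $l$,
\textsc{P.\ Corvaja} and Zannier \cite{CZ00,CZ05} used the Subspace Theorem
to treat solutions in which suitable gaps between the exponents are
comparable with the largest exponent. Perfect powers with four binary digits
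were dealt with in \cite{BBM,CZ13}. Other results with few terms, or under
gap conditions, appear in \cite{DNR,Mos,WX}, and counting estimates for
general $l$ in \cite{GOSS}. The obstacle has been that the exponents may have
many different orders of magnitude.

\subsection{Main results}

We remove this obstacle for arbitrary algebraic equations. Fix an integer
$b\ge2$. The \emph{weight} of an integer is the least number of terms needed
to write it as $\sum\pm b^{a_i}$ with $a_i\in\N=\{0,1,\dots\}$. An integer
with $l$ non-zero digits in base $b$ has weight at most $(b-1)l$.

\begin{thm}\label{thm:weight}
  Let $y\in\Z$ be a root of a monic polynomial of degree $d$ whose
  coefficients are integers of weight at most $l$. Then $y$ has weight at
  most $B=B(b,d,l)$.
\end{thm}

This is the counterpart of \cite[Thm.\ 1.1]{FMZ}. As there, the polynomial
has to be monic: in base $2$ the root of $3y-(4^n-1)$ has weight $n$. We also
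answer the question of Ghioca and Scanlon.

\begin{thm}\label{thm:GS}
  Let $f\in\Q[y]$ be non-constant and $c_1,\dots,c_l\in\Q$. There are
  finitely many identities
  \[
    f(g(z_1,\dots,z_s))=\sum_{i=1}^l c_ib^{r_i}z_1^{m_{i1}}\cdots z_s^{m_{is}},
    \qquad g\in\Q[z_1^{\pm1},\dots,z_s^{\pm1}],\quad r_i,m_{ij}\in\Z,
  \]
  such that the solutions of \eqref{eq:GS} in $\Q\times\Z^l$ are exactly
  those obtained by putting $z_j=b^{n_j}$, with $n_j\in\Z$, in one of them.
\end{thm}

Here $s$ depends on the identity, and $s=0$ corresponds to a sporadic
solution.

\subsection{Integral points on covers of tori over number fields}

Equation \eqref{eq:GS} concerns the points of the cover
$f(y)=c_1t_1+\dots+c_lt_l$ of $\Gm^l$ above $(b^\Z)^l$. The special shape of
this cover turns out to play no role. From now on $K$ is a number field and
$S$ a finite set of places containing the archimedean ones.

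\begin{thm}\label{thm:cover}
  Let $\pi:W\to\Gm^l$ be a finite morphism over $K$, and let
  $\Gamma\subset K^*$ be a finitely generated group of rank one. There is a
  finite set $\Psi$ of regular maps $\psi:\Gm^s\to W$, defined over $K$ and
  with $s=s_\psi\ge0$, such that
  \[
    \{P\in W(K):\pi(P)\in\Gamma^l\}=\bigcup_{\psi\in\Psi}\psi(\Gamma^{s}).
  \]
\end{thm}

This corresponds to \cite[Thm.\ 1.3]{FMZ}, where the ring is
$\mathbb{C}[x,x^{-1}]$, whose units modulo constants also have rank one.

\begin{cor}\label{cor:LV}
  Suppose $\#S\le2$, let $\pi:W\to\Gm^l$ be finite, and let $\Sigma$ be a
  set of $S$-integral points of $W$. Then all but finitely many points of
  $\Sigma$ lie on images of non-constant maps $\Gm\to W$. If $W$ is normal
  and geometrically irreducible, and $\pi$ is surjective and ramified, then
  $\Sigma$ is not Zariski dense.
\end{cor}

This is what the conjectures of \textsc{S.\ Lang} and \textsc{P.\ Vojta}
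predict for $W$ (see \cite[Ch.\ 14]{BG}). It applies to $\Z[1/p]$ and to the
integers of any real quadratic field, with no assumption on the dimension,
the Galois group or the branch locus. Taking
$\Gamma=\pm\bigl((1+\sqrt5)/2\bigr)^\Z$, Theorem \ref{thm:cover} also covers
polynomial values which are sums of $l$ Fibonacci numbers.

\subsection{An arithmetic `Bertini theorem'}

Let $f\in K[t_1,\dots,t_l,y]$ have degree $e>0$ in $y$. Following \cite{Z10},
we say that $f$ satisfies (PB) if $f(t_1^e,\dots,t_l^e,y)$ is irreducible
over $\Qb(t_1,\dots,t_l)$. By the toric Bertini theorem of \cite{FMZ},
$f(x^{a_1},\dots,x^{a_l},y)$ is then irreducible over $\Qb(x)$ for all
$(a_i)$ outside finitely many hyperplanes. We may now specialize $x$.

\begin{thm}\label{thm:hilbert}
  Let $f$ satisfy {\rm(PB)}, and let $b\in K^*$ not be a root of unity. Then
  $f(b^{a_1},\dots,b^{a_l},y)$ is irreducible over $K$ for all
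  $(a_1,\dots,a_l)\in\Z^l$ outside a finite union of affine hyperplanes.
\end{thm}

For $l=1$ this is a theorem of \textsc{P.\ D\`ebes} \cite{De}. For general
$l$, the results of \cite{Z10} produce many irreducible fibres above a dense
cyclic group, whereas Theorem \ref{thm:hilbert} confines \emph{all} the
reducible ones to a proper closed set. Condition (PB) is clearly necessary
for the conclusion to hold over every $K$. An immediate consequence is the
following.

\begin{cor}
  Under the same assumptions, $f(b^{n},b^{n^2},\dots,b^{n^l},y)$ is
  irreducible over $K$ for all large $n$.
\end{cor}

\subsection{An application to linear recurrences}

Corvaja, Ghioca, Scanlon and Zannier \cite{CGSZ} related the return sets of
endomorphisms of tori in characteristic $p$ to the equation
\begin{equation}\label{eq:rec}
  u_n=c_1b^{a_1}+\dots+c_lb^{a_l},\qquad a_1,\dots,a_l\in\N,
\end{equation}
where $(u_n)$ is a linear recurrence and $b=p$. They describe the case
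$l\ge3$ as beyond the known methods, and it has been studied under Vojta's
conjecture (see the discussion at the end of \cite{XY}). We determine the
shape of its solution set unconditionally.

\begin{thm}\label{thm:rec}
  Let $(u_n)$ be a linear recurrence of rational numbers, $b\ge2$ an integer
  and $c_i\in\Q$. The set of $n\in\N$ for which \eqref{eq:rec} is solvable
  is a finite union of sets of the form
  \[
    \mathcal P\qquad\text{or}\qquad
    \mathcal P\cap\{g(b^{m_1},\dots,b^{m_s}):(m_1,\dots,m_s)\in\mathcal C\}.
  \]
  Here $\mathcal P$ is an arithmetic progression (possibly a single point),
  $g$ is a Laurent polynomial over $\Q$, and $\mathcal C$ is the set of
  integer points of a rational polyhedron.
\end{thm}

\subsection{Groups of higher rank}

The method applies to arbitrary $S$-units, provided that a single place
detects their heights. We write $h=\log H$ for the Weil height and
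$x^k=x_1^{k_1}\cdots x_l^{k_l}$.

\begin{thm}\label{thm:local}
  Let $f\in K[t_1,\dots,t_l,y]$ be absolutely irreducible, and suppose that
  $f(0,\dots,0,y)$ has a simple root in $\Qb$. Let $v\in S$ and
  $\varepsilon>0$. The points $x\in(\Oc_S^*)^l$ such that $f(x,y)$ is
  reducible over $K$ and
  \[
    |x_i|_v\le H(x_i)^{-\varepsilon}\qquad(i=1,\dots,l)
  \]
  lie in a finite union of translates of proper subtori.
\end{thm}

The corresponding condition in \cite{CZ05} is
$\max_i|x_i|_v\le(\max_iH(x_i))^{-\varepsilon}$, which forces the heights
$h(x_i)$ to be comparable. For example, applying Theorem \ref{thm:local}
repeatedly with $v=2$, and fixing one exponent each time, shows that
$y^2=1+6^{a_1}+10^{a_2}+14^{a_3}$ has finitely many solutions in natural
numbers. With no assumption at the origin we have the following.

\begin{thm}\label{thm:dominant}
  Let $f$ satisfy {\rm(PB)}, let $v\in S$, and let
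  $\varepsilon:\Z^l\setminus\{0\}\to\R_{>0}$ be any function. There are a
  finite set $\mathcal N\subset\Z^l\setminus\{0\}$ and a number $C$ with the
  following property. If $x\in(\Oc_S^*)^l$ and $f(x,y)$ is not irreducible
  over $K$, then
  $\bigl|\log|x^k|_v\bigr|\le\varepsilon(k)h(x^k)+C$ for some
  $k\in\mathcal N$.
\end{thm}

These results do not settle the Lang--Vojta conjecture for general $S$. For
instance, they say nothing about the solutions of $y^2=1+2^{a_1}+3^{a_2}$
with $2^{a_1}$ and $3^{a_2}$ of nearly equal size.

\subsection{Non-standard sparse numbers}

The formulation of the fewnomial theorem proposed by
\textsc{A.\ Fornasiero} (see \cite[\S1.5]{FMZ}) has an exact analogue, and
this is the statement we shall actually prove. Let $\ns K$ be an ultrapower
of $K$, let $b\in K^*$ not be a root of unity, and consider the ring
\[
  \Fc=\{c_1b^{n_1}+\dots+c_lb^{n_l}: l\in\N,\ c_i\in K,\ n_i\in\ns\Z\}.
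\]

\begin{thm}\label{thm:main}
  The fraction field of $\Fc$ is algebraically closed in $\ns K$.
  Consequently $\Fc$ is integrally closed in $\ns K$.
\end{thm}

\subsection{Methods and effectivity}

We sort the variables by their orders of magnitude, as in \cite{Z08,FMZ}. The
function field inequality used there has no available substitute in
arithmetic. Instead we replace the given cover by a \emph{product} of covers,
one for each order of magnitude, and prove an irreducibility theorem for such
products.

The proof of the latter combines several known ideas: Runge's method (see
\cite[\S9.6]{BG}), the simultaneous use of many solutions as in the work of
\textsc{K.\ Roth} and of \textsc{G.\ Faltings} and
\textsc{G.\ W\"ustholz} \cite{FW}, and Faltings' Product Theorem \cite{Fa}.
Pad\'e approximation in the variable of small height already appears in
\cite{CZ13}. For the non-standard view of Hilbert irreducibility see
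\cite{Ro}. Because several solutions are used, our results are not effective.

\section{Conventions and reductions}

\subsection{Notation}

The absolute values $|\cdot|_w$ of a number field $L$ extend the usual ones
on $\Q$ and carry the weights $n_w=[L_w:\Q_w]/[L:\Q]$. For a non-zero
polynomial $G$, we let $|G|_w$ be the largest absolute value of a coefficient
and $h(G)=\sum_wn_w\log|G|_w$. For $k\in\N^\nu$, we let $|k|$ be the sum of
its entries.

Fix a non-principal ultrafilter on $\N$. The words `almost all $n$' refer to
it, and $\ns Y$ is the corresponding ultrapower of a set $Y$. For
non-standard reals, $\alpha=O(\beta)$ means that $\alpha/\beta$ is finite,
and $\alpha=o(\beta)$ that it is infinitesimal. We shall often use the
following \emph{compactness principle}: if $Y_1,Y_2,\ldots\subset Y$ and
$\ns Y=\bigcup_i\ns Y_i$, then finitely many $Y_i$ cover $Y$. Indeed,
otherwise a sequence $y_n\in Y\setminus(Y_1\cup\dots\cup Y_n)$ defines a
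point lying in no $\ns Y_i$.

Inside the algebraically closed field $\ns\Qb$ we put
\[
  \KK=\bigcup_K\ns K,\qquad \UU=\bigcup_{K,S}\ns{\Oc_{K,S}^*},
\]
the unions being over all number fields $K$ and all finite $S$. An element of
$\KK$ of finite height lies in $\Qb$, by Northcott's theorem. The group $\UU$
contains $\Qb^*$ and all roots of its own elements, because the $n$-th powers
have finite index in $\Oc_S^*$.

\subsection{Reduction to the non-standard statement}

Since $\ns\Z/\Z$ is torsion-free, every finite subset of $\ns\Z$ lies in a
subgroup $\Z\oplus\Z n_1\oplus\dots\oplus\Z n_s$. Choose a place with
$|b|_v\ne1$. Distinct monomials in $b^{n_1},\dots,b^{n_s}$ then have absolute
values with infinite or infinitesimal ratio, so these elements are
algebraically independent. Thus $\Fc$ is a directed union of Laurent
polynomial rings $K[b^{\pm n_1},\dots,b^{\pm n_s}]$. In particular it is
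integrally closed in its fraction field, and the second assertion of Theorem
\ref{thm:main} follows from the first.

\begin{proof}[Deduction of Theorem \ref{thm:weight} from Theorem \ref{thm:main}]
  Let $\Fc_0\subset\ns\Q$ be the ring of finite sums $\sum\pm b^{n_i}$ with
  $n_i\in\ns\Z$. It is a directed union of Laurent polynomial rings over
  $\Z[1/b]$, so it is integrally closed in its fraction field, and hence in
  $\ns\Q$. By compactness, the integers $y$ of the theorem are sums of
  boundedly many terms $\pm b^n$ with $n\in\Z$. The terms with $n<0$ add up
  to an integer of bounded size, and can be replaced by terms $\pm1$.
\end{proof}

\begin{proof}[Deduction of Theorems \ref{thm:cover} and \ref{thm:GS} from Theorem \ref{thm:main}]
  Write $\Gamma$ as the product of a finite group and $b^\Z$. The variety
  $W$ is affine. Consider the countable set of regular maps
  $\psi:\Gm^s\to W$ over $K$ such that the components of $\pi\circ\psi$ are
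  monomials with coefficients in $\Gamma$. For each of them,
  $\psi(\Gamma^s)$ lies in the set to be described.

  Let $P\in W(\ns K)$ with $\pi(P)\in\ns\Gamma^l$. The coordinates of $P$
  are integral over $\Fc$, so they lie in a ring
  $K[b^{\pm n_1},\dots,b^{\pm n_s}]$ as above. We may enlarge this ring so
  that the coordinates of $\pi(P)$ are monomials with coefficients in
  $\Gamma$. By algebraic independence, $P=\psi(b^{n_1},\dots,b^{n_s})$ for
  one of our maps $\psi$. Compactness gives Theorem \ref{thm:cover}. Theorem
  \ref{thm:GS} is the case of the cover $f(y)=\sum c_it_i$ with
  $\Gamma=b^\Z$.
\end{proof}

\subsection{Results used in the proof}

The first is Siegel's lemma \cite[Cor.\ 2.9.9]{BG}.

\begin{lem}\label{lem:siegel}
  A homogeneous linear system over $K$ in $N$ unknowns, of rank at most
  $N/2$ and with matrix of height at most $h_0$, has a non-zero solution in
  $K^N$ of projective height at most $h_0+\frac12\log N+C(K)$.
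\end{lem}

The second is due to \textsc{J.-H.\ Evertse}.

\begin{lem}\label{lem:evertse}
  Let $\gamma_1u_1+\dots+\gamma_nu_n=0$, with $\gamma_i\in K^*$,
  $u_i\in\Oc_S^*$ and no vanishing proper subsum. Then
  $h(u_i/u_j)\le C(1+\max_k h(\gamma_k))$ for all $i,j$, where
  $C=C(K,S,n)$.
\end{lem}

Indeed, by \cite[Thm.\ 1]{Ev84} there are only finitely many projective
points $x=(x_1:\dots:x_n)$ with $S$-integral coordinates, vanishing sum, no
vanishing proper subsum, and
$\sum_{w\in S}\sum_in_w\log|x_i|_w\le h(x)/2$. Clear the denominators of the
$\gamma_i$ and take $x_i=\gamma_iu_i$. The left side is then at most
$\sum_ih(\gamma_i)$, and the lemma follows.

The third is the arithmetic Product Theorem.

\begin{lem}\label{lem:product}
  Let $X_1,\dots,X_q$, with $q\ge2$, be groups of variables, and let
  $\varepsilon>0$. There is a number $C$, depending only on $\varepsilon$
  and on the numbers of variables, with the following property. Let
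  $Q\in K[X_1,\dots,X_q]$ be non-zero and of degree at most $d_\mu$ in
  $X_\mu$, where $d_\mu\ge Cd_{\mu+1}>0$. Suppose that all the derivatives
  $\partial^\kappa Q$ with $\sum_\mu|\kappa_\mu|/d_\mu\le\varepsilon$ vanish
  at a $K$-point $(\xi_1,\dots,\xi_q)$. Then for some $\mu$ there is a
  non-zero $R\in K[X_\mu]$ with
  \[
    R(\xi_\mu)=0,\qquad \deg R\le C,\qquad
    d_\mu h(R)\le C(h(Q)+d_1+\dots+d_q).
  \]
\end{lem}

This follows from the Corollary to Theorems 1 and 2 of \cite{Ev95}, an
explicit form of \cite[\S3]{Fa}. That result places the point on a proper
product subvariety $V_1\times\dots\times V_q$ of the ambient multiprojective
space. The $V_\mu$ are defined over an extension of $K$ of bounded degree,
they have bounded degrees, and $d_\mu h(V_\mu)$ obeys the stated bound. The
Chow form of a proper factor $V_\mu$ yields an equation for it, of bounded
degree and of height at most $h(V_\mu)+O(1)$. We take for $R$ its norm to
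$K$.

Finally, we need some standard facts on the henselization $R^h$ of a local
ring $(R,\mf)$; see \cite[Ch.\ V and VIII]{Ra} and \cite{EP}.

\begin{enumerate}
\item[(H1)] A local homomorphism from $R$ to a henselian local ring extends
  to a local homomorphism on $R^h$. Valuation rings of algebraically closed
  fields are henselian, and so are finite local algebras over henselian
  rings.
\item[(H2)] Every finite subset of $R^h$ lies in a ring $R[z]_{(\mf,z)}$,
  where $z\in\mf R^h$ is a root of a monic $g\in R[Z]$ with $g(0)\in\mf$ and
  $g'(0)\notin\mf$.
\item[(H3)] If $R$ is a valuation ring with divisible value group and
  algebraically closed residue field of characteristic zero, then the
  fraction field of $R^h$ is an algebraic closure of that of $R$.
\end{enumerate}

\section{Outline of the argument}

This section is only meant as a guide. Consider
\[
  y^2=1+x_1+x_2,\qquad x_i=2^{a_i},\quad a_1\le a_2,\quad a_1\to\infty,
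\]
and give the variable $X_i$ the weight $a_i$. Siegel's lemma provides a
function $P_0+P_1\sqrt{1+X_1+X_2}$ of weighted degree at most $D$, with small
coefficients, which vanishes at the origin to weighted order nearly
$\sqrt2\,D$. Its value at a solution is an integer of size about $2^D$,
divisible by a much larger power of $2$. So it is zero. If $a_2/a_1$ is
bounded, this is Runge's method, and it yields a linear relation between the
exponents.

If $a_1=o(a_2)$, the degree $D/a_1$ in $X_1$ is unbounded. To contradict the
vanishing we would have to differentiate about $\varepsilon D/a_1$ times in
$X_1$. Each derivative introduces the denominator $1+x_1+x_2$, of height
about $a_2$, and the total cost is far greater than $D$.

The remedy is to factor
\[
  \sqrt{1+x_1+x_2}=\sqrt{1+x_1}\,\sqrt{1+x_2/\delta},\qquad\delta=1+x_1,
\]
and to \emph{freeze} $\delta$. That is, we work with the function
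$\sqrt{1+X_1}\sqrt{1+X_2/\delta}$, in which $\delta$ is a number. A
derivative in $X_i$ now costs only $O(a_i)$. The price is that $\delta$
enters the coefficients, but it contributes only $O(a_1D/a_2)=o(D)$ to their
height.

A general algebraic function does not factor in this way. However, the
coefficients of its expansion in the large variables lie in a finite
extension of the field of the small ones. Expanding them in a basis of this
extension, we write the function as a \emph{sum} of products of the same
kind. The individual factors no longer take rational values at a solution, so
we need to prove more: the fields generated by their values have the largest
possible degrees and are linearly disjoint.

For this we make the auxiliary function vanish on all the branches
\emph{except} the one which is rational at the origin. A reducible fibre has
a Galois orbit which avoids that branch, and we evaluate there. If the cover
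has degree $e$, this gains a factor $e/(e-1)$ in the count of unknowns. With
$m$ solutions at once it gains $(e/(e-1))^m$, which is enough to pay for all
the other places of $S$.

\section{From algebraic functions to products of covers}\label{sec:blocks}

Fix a place $v$ of $\Qb$, with absolute value $|\cdot|$. For a positive
infinite $A\in\ns\R$ put
\[
  \Oc_A=\{u\in\ns\Qb:\log^+|u|=o(A)\},\qquad \KK_A=\{u\in\KK:h(u)=o(A)\}.
\]
Then $\Oc_A$ is a valuation ring of $\ns\Qb$. Its maximal ideal $\mf_A$
consists of the $u$ with $|u|\le\exp(-cA)$ for some real $c>0$. Since
$\bigl|\log|u|\bigr|\le[K:\Q]h(u)$ on $K^*$, the field $\KK_A$ is contained
in $\Oc_A$. All these objects depend only on the order of magnitude of $A$.
We call $u\in\UU$ \emph{contracting} if $h(u)$ is infinite and
$u\in\mf_{h(u)}$.

\begin{defn}\label{def:block}
  A \emph{block} is a pair $(\xi,g)$, where $\xi\in\UU^\nu$ has infinite
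  \emph{size} $A=\sum_ih(\xi_i)$ and $g\in\KK_A[X_1,\dots,X_\nu,Z]$, such
  that:
  \begin{enumerate}
  \item $\xi_i\in\mf_A$ for all $i$;
  \item $\xi^k\notin\KK_A$ for all non-zero $k\in\Z^\nu$;
  \item $g$ is monic in $Z$ and absolutely irreducible, and
    $g(0,0)=0\ne\partial_Zg(0,0)$.
  \end{enumerate}
  A \emph{tower} is a finite sequence of blocks whose sizes satisfy
  $A_s=o(A_{s+1})$.
\end{defn}

The Diophantine part of the paper is the following statement, which is proved
in Section \ref{sec:approx}.

\begin{prop}\label{prop:field}
  For every tower $(\xi_s,g_s)_{s=1}^r$, the algebra
  \[
    \KK[Z_1,\dots,Z_r]/(g_1(\xi_1,Z_1),\dots,g_r(\xi_r,Z_r))
  \]
  is a field.
\end{prop}

We now show how towers arise. Let $x_1,\dots,x_l$ be contracting, and let
$f\in\Qb[t_1,\dots,t_l,Y]$ satisfy $f(0,0)=0\ne\partial_Yf(0,0)$. Hensel's
lemma, in the valuation ring of finite elements of $\ns\Qb$, shows that
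$f(x,Y)$ has a unique infinitesimal root $y$. Let $F\subset\KK$ be any field
containing $\Qb$ and all the roots $x_i^{1/n}$.

\begin{prop}\label{prop:separate}
  There are a tower $(\xi_s,g_s)_{s=1}^r$ defined over $F$, with sizes
  $O(\max_ih(x_i))$, and roots $z_s$ of $g_s(\xi_s,Z)$, such that
  $y\in F(z_1,\dots,z_r)$.
\end{prop}

\begin{proof}
  We argue by induction on $l$. For $l=0$ we have $y=0$ and take the empty
  tower. For $l>0$ put $A=\max_ih(x_i)$, and reorder the variables so that
  $x=(x',x'')$, where $x'$ consists of the coordinates of height $o(A)$. The
  tuple $x''$ is non-empty and has entries in $\mf_A$. Let $y'$ be the
  infinitesimal root of $f(x',0,Y)$. By induction,
  $y'\in F(z_1,\dots,z_{r-1})$ for a tower with sizes $o(A)$. Put
  $E=F\cap\KK_A$ and $E'=E(y')$. Since $y'$ is algebraic over $E$ and
  infinitesimal, $E'=E[y']\subset\Oc_A$.

  \smallskip
  \emph{Coordinates for the last block.} Let $\Lambda\subset F\cap\UU$ be
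  the group of elements having a positive power in
  $\langle x_1,\dots,x_l\rangle$. The quotient $V=\Lambda/(\Lambda\cap\KK_A)$
  is a $\Q$-vector space of finite dimension $\nu\ge1$. The standard part of
  $-\log|u|/A$ defines a linear form $\ell:V\to\R$ which is positive on the
  $x_i''$.

  The linear forms with this positivity property make up an open convex
  cone. Hence it contains a basis $\ell_1,\dots,\ell_\nu$ of rational forms
  of which $\ell$ is a combination with positive coefficients. After
  scaling, the $\ell_j$ take integer values on the $x_i''$. Lift the dual
  basis to $\xi_1,\dots,\xi_\nu\in\Lambda$. Then $\ell(\xi_j)>0$, the size of
  $\xi$ has the order of magnitude of $A$, conditions (1) and (2) of
  Definition \ref{def:block} hold, and
  \[
    x_i''=\beta_i\xi^{q_i},\qquad \beta_i\in E^*,\quad
    q_i\in\N^\nu\setminus\{0\}.
  \]

  \smallskip
  \emph{The polynomial of the last block.} Let $R=E[X]_{(X)}$, where
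  $X=(X_1,\dots,X_\nu)$. By (H1), the substitution $X\mapsto\xi$ extends to
  a local homomorphism $\iota:R^h\to\Oc_A$. The ring $R'=E'\otimes_ER^h$ is
  local and henselian, with residue field $E'$ and maximal ideal generated
  by $X$. We extend $\iota$ to $R'$ by $E'$-linearity. Consider
  \[
    \tilde f(X,Y)=f\bigl(x',(\beta_iX^{q_i})_i,Y\bigr)\in E[X,Y].
  \]
  We have $\tilde f(0,y')=0$. Moreover $\partial_Y\tilde f(0,y')$ is
  infinitely close to $\partial_Yf(0,0)$, so it is non-zero. Therefore
  $\tilde f$ has a root $\vartheta\in R'$ with residue $y'$. Its image
  $\iota(\vartheta)$ is a root of $f(x,Y)$ congruent to $y'$ modulo $\mf_A$.
  It is thus infinitesimal, and so it equals $y$.

  Write $\vartheta=\sum_j(y')^j\vartheta_j$ with $\vartheta_j\in R^h$. By
  (H2), all the $\vartheta_j$ lie in $E[X,z]_{(X,z)}$, where $z$ is in the
  maximal ideal of $R^h$ and is a root of a monic $g\in R[Z]$ with
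  $g(0,0)=0\ne\partial_Zg(0,0)$. Multiplying $z$ by a common denominator of
  the coefficients, we may assume $g\in E[X,Z]$. Then we replace $g$ by its
  unique monic irreducible factor vanishing at the origin. This factor is
  absolutely irreducible, since the origin is a smooth rational point of it.

  So $(\xi,g)$ is a block which extends the tower. With $z_r=\iota(z)$ we
  get $y\in E(\xi,y',z_r)\subset F(z_1,\dots,z_r)$.
\end{proof}

\begin{cor}\label{cor:disjoint}
  The fields $F(y)$ and $\KK$ are linearly disjoint over $F$.
\end{cor}

\begin{proof}
  By Proposition \ref{prop:field},
  \[
    [\KK(z_1,\dots,z_r):\KK]=\prod_s\deg_Zg_s\ge[F(z_1,\dots,z_r):F].
  \]
  Hence $F(z_1,\dots,z_r)$ is linearly disjoint from $\KK$ over $F$, and so
  is its subfield $F(y)$.
\end{proof}

\section{Diophantine approximation}\label{sec:approx}

This section is devoted to the proof of Proposition \ref{prop:field}.

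\subsection{Two lemmas}

Given a place $w$, a power series $a=\sum a_kX^k$ and positive radii
$\rho=(\rho_i)$, let $\|a\|$ be $\sum_k|a_k|_w\rho^k$ if $w$ is archimedean
and $\sup_k|a_k|_w\rho^k$ otherwise. This norm is submultiplicative, and
$|a_k|_w\le\|a\|\rho^{-k}$. The next lemma is a form of Eisenstein's theorem.

\begin{lem}\label{lem:eisenstein}
  Let $L$ be a number field, and let $G\in L[X_1,\dots,X_\nu,Z]$ have total
  degree at most $\delta$, with $G(0,0)=0\ne\partial_ZG(0,0)$. Let
  $z\in L[[X]]$ be its root with $z(0)=0$. There are numbers
  $\rho_w\in(0,1]$, all but finitely many equal to $1$, such that
  \[
    \sum_wn_w\log(1/\rho_w)\le2h(G)+C(\nu,\delta)
  \]
  and the following holds at each place $w$, with all radii equal to
  $\rho_w$. We have $\|z\|\le1$, and the series
  $\partial_ZG(0,0)/\partial_ZG(X,z)$ has norm at most $2$ if $w$ is
  archimedean and at most $1$ otherwise.
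\end{lem}

\begin{proof}
  Scale $G$ so that $G=Z-G_1$, where every monomial of $G_1$ is divisible by
  $Z^2$ or by some $X_i$. Then $|G|_w\ge1$. Put $\sigma=(c_w|G|_w)^{-1}$ and
  $\rho_w=\sigma^2$. Here $c_w=1$ at the finite places, and $c_w$ is large
  in terms of $\nu,\delta$ at the archimedean ones.

  If $\|a\|\le\sigma$, each term of $G_1(X,a)$ has norm at most
  $|G|_w\sigma^2=\sigma/c_w$, so $\|G_1(X,a)\|\le\sigma$. In the same way
  $\|\partial_ZG_1(X,a)\|$ is at most $1/2$ if $w$ is archimedean, and at
  most $1$ otherwise. The iterates of $a\mapsto G_1(X,a)$, starting from
  $0$, converge $X$-adically to $z$. Thus $\|z\|\le\sigma$. The last
  assertion follows from $1/\partial_ZG=\sum_n(\partial_ZG_1)^n$.
\end{proof}

\begin{lem}\label{lem:free}
  Let $(\xi,g)$ be a block of size $A$ with $\xi\in(\ns{\Oc_S^*})^\nu$,
  represented by a sequence $\xi(n)$. For every $C_0$ there is a real
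  $\eta_0>0$ such that, for almost all $n$, no non-zero $R\in K[X]$ with
  $\deg R\le C_0$ and $h(R)\le\eta_0A(n)$ vanishes at $\xi(n)$.
\end{lem}

\begin{proof}
  If $R(\xi(n))=0$, normalize one coefficient of $R$ to be $1$ and apply
  Lemma \ref{lem:evertse} to a minimal vanishing subsum. This gives $k\ne0$
  with $|k_i|\le C_0$ and $h(\xi(n)^k)\le C(1+h(R))$. On the other hand, by
  Definition \ref{def:block}(2) there is a real $c'>0$ such that
  $h(\xi^k)\ge c'A$ for these finitely many $k$. As $A$ is infinite,
  $\eta_0=c'/(2C)$ will do.
\end{proof}

\subsection{Choice of the parameters}

Suppose that Proposition \ref{prop:field} fails for some tower. Choose $K$
and $S$ such that the $\xi_s$ have entries in $\ns{\Oc_S^*}$, the $g_s$ have
coefficients in $\ns K$, and the algebra in question has a zero divisor
defined over $\ns K$. We also write $v$ for the induced place of $K$, which
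lies in $S$.

Let $e=\prod_s\deg_Zg_s$, so that $e\ge2$. Let $\nu$ be the total number of
coordinates of $\xi_1,\dots,\xi_r$, let $\delta$ bound the total degrees of
the $g_s$, and let $c>0$ be a real number with $-\log|\xi_{s,i}|\ge cA_s$ for
all $s,i$. Choose $\tau\in(0,1]$ with $(e-1)(1+\tau)^\nu<e$, and put
\[
  \theta=\frac{n_v\tau}{2\,\#S},\qquad
  \gamma=\Bigl(\frac{2[K:\Q]}{c\,\theta}+1\Bigr)^{-\#S}.
\]
Then choose $m\ge2$ so large that
\begin{equation}\label{eq:m}
  3(e-1)^m(1+\tau)^{m\nu}\le\gamma e^m.
\end{equation}

From now on $C$ denotes various positive constants which depend only on the
data fixed so far. We shall specify one more such constant
$C_0\ge2\delta^2$ in \S\ref{sub:zero}. Finally, $\eta>0$ is a real number
which is sufficiently small in terms of all these constants and of the
numbers $\eta_0$ attached to $C_0$ by Lemma \ref{lem:free}.

Represent the tower by a sequence of standard data, and pick $m$ terms of
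this sequence one after the other. We obtain $mr$ standard pairs
$(\xi_\mu,g_\mu)$, with sizes $A_\mu=\sum_ih(\xi_{\mu,i})$. They are indexed
by $\mu=(j,s)$, with $1\le j\le m$ and $1\le s\le r$, in lexicographic order,
and each has its own variables $X_\mu,Z_\mu$. Since the sizes in the tower
are infinite, we can make the choice so that:
\begin{enumerate}
\item[(a)] the $\xi_{\mu,i}$ are $S$-units, and
  $\lambda_{\mu,i}:=-\log|\xi_{\mu,i}|_v\ge cA_\mu$;
\item[(b)] $g_\mu\in K[X_\mu,Z_\mu]$ satisfies Definition \ref{def:block}(3)
  and has the same degrees as $g_s$;
\item[(c)] $h(g_\mu)+1\le\eta A_\mu$, and $A_\mu\le\eta A_{\mu'}$ for
  $\mu<\mu'$;
\item[(d)] no non-zero $R\in K[X_\mu]$ with $\deg R\le C_0$ and
  $h(R)\le\eta^{1/2}A_\mu$ vanishes at $\xi_\mu$;
\item[(e)] for each $j$, the algebra
  $\mathcal B_j=\bigotimes_{s}K[Z]/(g_{(j,s)}(\xi_{(j,s)},Z))$ is not a
  field.
\end{enumerate}
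The discriminant of $g_\mu$ with respect to $Z_\mu$ is non-zero, of degree at
most $2\delta^2$ and of height at most $C\eta A_\mu$. By (d) it does not
vanish at $\xi_\mu$. So each $g_\mu(\xi_\mu,Z)$ is separable, and each
$\mathcal B_j$ is reduced.

With all this fixed, we let a real parameter $D$ tend to infinity, and put
$T=(1+\tau)D$. Constants implied by $O(\cdot)$ may depend on everything
except $D$.

\subsection{The auxiliary function}

Write $X$, $Z$, $\xi$, $\lambda$ for the full tuples, and put
\[
  \Ac=K[X,Z]/(g_\mu)_\mu,\qquad \widehat\Ac=\Ac\otimes_{K[X]}K[[X]].
\]
The monomials $Z^i$ with $0\le i_\mu<\deg_Zg_\mu$ form a basis of $\Ac$ over
$K[X]$, of cardinality $e^m$. The ring $\Ac$ is a domain, being a tensor
product of geometrically integral $K$-algebras.

Let $z_\mu\in K[[X_\mu]]$ be the root of $g_\mu$ vanishing at the origin, and
write $g_\mu=(Z_\mu-z_\mu)g_\mu^*$. Since
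$g_\mu^*(X_\mu,z_\mu)=\partial_Zg_\mu(X_\mu,z_\mu)$ is a unit, we may define
\[
  \ee_\mu=\frac{g_\mu^*(X_\mu,Z_\mu)}{g_\mu^*(X_\mu,z_\mu)},\qquad
  \ee=\prod_{j=1}^m\Bigl(1-\prod_{s=1}^r\ee_{(j,s)}\Bigr).
\]
The element $\ee_\mu$ is the idempotent which cuts out the branch
$Z_\mu=z_\mu$. Hence $\ee$ is an idempotent, and $\ee\widehat\Ac$ is a free
direct summand of $\widehat\Ac$ of rank $(e-1)^m$ over $K[[X]]$.

Lemma \ref{lem:eisenstein} and (c) give radii $\rho_{\mu,w}$ for the
variables $X_\mu$, with
\begin{equation}\label{eq:rho}
  \sum_wn_w\log(1/\rho_{\mu,w})\le C\eta A_\mu.
\end{equation}
Write $\ee Z^i=\sum_{i'}E_{i,i'}Z^{i'}$. The series $E_{i,i'}$ are
polynomials over $K$ in the $X_\mu$, the $z_\mu$ and the
$1/\partial_Zg_\mu(X_\mu,z_\mu)$. So, for these radii,
$\|E_{i,i'}\|\le B_w$, where the numbers $B_w\ge1$ are independent of $D$ and
all but finitely many equal $1$.

Let $\Delta(D)=\{k\in\N^{m\nu}:\lambda\cdot k\le D\}$. For $k\in\Delta(D)$
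and $w\in S$, condition (a) gives
\[
  |k_\mu|\le\frac{D}{cA_\mu},\qquad
  \bigl|\log|\xi^k|_w\bigr|\le[K:\Q]\sum_\mu|k_\mu|A_\mu\le\frac{[K:\Q]D}{c}.
\]
By the box principle there is a subset $\mathcal K\subset\Delta(D)$ with
$\#\mathcal K\ge\gamma\,\#\Delta(D)$ such that, for a fixed
$k_0\in\mathcal K$,
\begin{equation}\label{eq:box}
  \bigl|\log|\xi^{k-k_0}|_w\bigr|\le\theta D\qquad(k\in\mathcal K,\ w\in S).
\end{equation}
Note that $\gamma$ was chosen before $m$.

\begin{lem}\label{lem:aux}
  For large $D$ there is a non-zero
  $\Phi=\sum_i\sum_{k\in\mathcal K}c_{i,k}X^kZ^i\in\Ac$, with
  $h(\Phi)\le C\eta D$, such that the coordinates of $\ee\Phi$ in the basis
  $(Z^i)$ involve only monomials $X^k$ with $\lambda\cdot k>T$.
\end{lem}

\begin{proof}
  There are $N=e^m\#\mathcal K$ unknowns $c_{i,k}$. The conditions say that
  $\ee\Phi$ vanishes in a quotient of $\ee\widehat\Ac$ of dimension
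  $(e-1)^m\#\Delta(T)$ over $K$. This number therefore bounds the rank of
  the system. As $\#\Delta(T)/\#\Delta(D)\to(1+\tau)^{m\nu}$, the rank is at
  most $N/2$ by \eqref{eq:m}.

  The entries of the matrix are coefficients of monomials $X^k$, with
  $k\in\Delta(T)$, in the series $E_{i,i'}$. At $w$ they are bounded by
  $B_w\prod_\mu\rho_{\mu,w}^{-T/(cA_\mu)}$. By \eqref{eq:rho}, the matrix
  has height at most $C\eta D+O(1)$. Since $\log N=O(\log D)$, Lemma
  \ref{lem:siegel} concludes the proof.
\end{proof}

\subsection{Vanishing at the solutions}

By \eqref{eq:rho} and (a) we have
$\log(2/\rho_{\mu,v})\le C\eta\lambda_{\mu,i}$, that is,
\begin{equation}\label{eq:inside}
  2|\xi_{\mu,i}|_v/\rho_{\mu,v}\le\exp(-(1-C\eta)\lambda_{\mu,i})<1.
\end{equation}
In particular $z_\mu(\xi_\mu)$ converges in $K_v$. For each $j$, the values
$z_{(j,s)}(\xi_{(j,s)})$ define a homomorphism $\mathcal B_j\to K_v$, whose
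kernel is a maximal ideal. As $\mathcal B_j$ is reduced and not a field, it
has a \emph{different} maximal ideal. Let $(\zeta_{(j,s)})_s\in\Qb^{\,r}$ be
a point belonging to the latter, and let $M$ be the field generated over $K$
by all the $\zeta_\mu$. By construction, at \emph{every} place $w$ of $M$
above $v$,
\begin{equation}\label{eq:avoid}
  \text{for each $j$ there is an $s$ with}\quad
  \zeta_{(j,s)}\ne z_{(j,s)}(\xi_{(j,s)})\ \text{ in }M_w.
\end{equation}

Introduce new variables $U=(U_{\mu,i})$, and write $\xi(1+U)$ for the tuple
with entries $\xi_{\mu,i}(1+U_{\mu,i})$. The polynomial
\[
  G_\mu(U_\mu,Z)=g_\mu(\xi_\mu(1+U_\mu),\zeta_\mu+Z)
\]
has a simple root at the origin, and $h(G_\mu)\le CA_\mu$. By Lemma
\ref{lem:eisenstein} there is a series $\zeta_\mu(U_\mu)\in M[[U_\mu]]$ with
constant term $\zeta_\mu$ and
$g_\mu(\xi_\mu(1+U_\mu),\zeta_\mu(U_\mu))=0$. There are also radii
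$\sigma_{\mu,w}\le1$, indexed by the places of $M$, for which
\begin{equation}\label{eq:sigma}
  \|\zeta_\mu(U_\mu)-\zeta_\mu\|\le1,\qquad
  \sum_wn_w\log(1/\sigma_{\mu,w})\le CA_\mu.
\end{equation}
It is essential that this bound involves only the size of the block $\mu$
itself. Put
\[
  \varphi(U)=\Phi(\xi(1+U),\zeta(U))=\sum_\kappa\varphi_\kappa U^\kappa\in M[[U]].
\]

\begin{lem}\label{lem:vanish}
  There is a number $\varepsilon>0$, independent of $C_0$, $\eta$ and $D$,
  such that $\varphi_\kappa=0$ whenever
  $\sum_\mu|\kappa_\mu|A_\mu\le\varepsilon D$ and $D$ is large.
\end{lem}

\begin{proof}
  At a place $w$ of $M$ we take norms of series in $U$ with the radii
  $\sigma_{\mu,w}$. Suppose first that $w\nmid v$. We estimate
  $\xi^{-k_0}\varphi$ term by term, using \eqref{eq:box} and
  \eqref{eq:sigma}, and find
  \begin{equation}\label{eq:away}
    \log\|\xi^{-k_0}\varphi\|\le\log|\Phi|_w+\chi_w\theta D+\omega_w.
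  \end{equation}
  Here $\chi_w=1$ if $w$ lies above $S$, and $\chi_w=0$ otherwise. The term
  $\omega_w\ge0$ accounts for the powers $\zeta(U)^i$ and, at archimedean
  places, for the number $N$ of terms and for $\|(1+U)^k\|\le2^{|k|}$. Since
  $|k|\le\sum_\mu D/(cA_\mu)\le C\eta D$, we have
  $\sum_wn_w\omega_w\le C\eta D+O(\log D)$.

  Now let $w\mid v$. By \eqref{eq:inside}, the substitution
  $X\mapsto\xi(1+U)$, $Z\mapsto\zeta(U)$ defines a ring homomorphism, with
  values in $M_w[[U]]$, on those elements of $\widehat\Ac$ whose coordinates
  have finite norm for the radii $\rho_{\mu,v}$. It sends $\ee_\mu$ to an
  idempotent of a domain, so to $0$ or $1$. If
  $\zeta_\mu\ne z_\mu(\xi_\mu)$, then $g_\mu^*(\xi_\mu,\zeta_\mu)=0$, so the
  image of $\ee_\mu$ has constant term $0$ and is itself $0$. By
  \eqref{eq:avoid}, the image of $\ee$ is therefore $1$, and
  \[
    \varphi=(\ee\Phi)(\xi(1+U),\zeta(U)).
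  \]
  The coordinates of $\ee\Phi$ have norm at most $NB_v|\Phi|_v$ for the radii
  $\rho_{\mu,v}$, and involve only monomials with $\lambda\cdot k>T$. By
  \eqref{eq:inside}, the substitution gains a factor $\exp(-(1-C\eta)T)$.
  Since $-\log|\xi^{k_0}|_v=\lambda\cdot k_0\le D$, we obtain
  \begin{equation}\label{eq:atv}
    \log\|\xi^{-k_0}\varphi\|\le\log|\Phi|_w-\tau D+C\eta D+O(\log D).
  \end{equation}

  Suppose that $\varphi_\kappa\ne0$. At every place we have
  $|\varphi_\kappa|_w\le\|\varphi\|\prod_\mu\sigma_{\mu,w}^{-|\kappa_\mu|}$.
  The weights of the places above $v$ add up to $n_v$, and those of the
  places above $S$ to at most $\#S$. The product formula for
  $\xi^{-k_0}\varphi_\kappa$, together with \eqref{eq:sigma},
  \eqref{eq:away} and \eqref{eq:atv}, gives
  \[
    0\le h(\Phi)+\#S\,\theta D-n_v\tau D+C\sum_\mu|\kappa_\mu|A_\mu
    +C\eta D+O(\log D).
  \]
  Now $\#S\,\theta=n_v\tau/2$ and $h(\Phi)\le C\eta D$. For small $\eta$ and
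  large $D$ it follows that $C\sum_\mu|\kappa_\mu|A_\mu>n_v\tau D/4$, which
  proves the lemma.
\end{proof}

\subsection{The contradiction}\label{sub:zero}

Let $Q\in K[X]$ be the determinant of multiplication by $\Phi$ on $\Ac$. It
is non-zero because $\Ac$ is a domain, and it is a multiple of $\Phi$ in
$\Ac$ by the Cayley--Hamilton theorem. Hence $Q(\xi(1+U))$ is a multiple of
$\varphi$ in $M[[U]]$. By Lemma \ref{lem:vanish},
\[
  \partial^\kappa Q(\xi)=0\qquad\text{whenever}\quad
  \sum_\mu|\kappa_\mu|A_\mu\le\varepsilon D.
\]
Expanding the determinant, we find
\[
  \deg_{X_\mu}Q\le\frac{e^mD}{cA_\mu}+O(1),\qquad
  h(Q)\le e^mh(\Phi)+O(\log D)\le C\eta D.
\]

Put $C_1=2e^m/c$ and $d_\mu=\lceil C_1D/A_\mu\rceil$. For large $D$ we have
$\deg_{X_\mu}Q\le d_\mu\le2C_1D/A_\mu$. So $\partial^\kappa Q(\xi)=0$
whenever $\sum_\mu|\kappa_\mu|/d_\mu\le\varepsilon/(2C_1)$. Moreover, by (c),
consecutive $d_\mu$ have ratio at least $1/(2\eta)$, and
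$\sum_\mu d_\mu\le C\eta D$.

We now define $C_0$ as the larger of $2\delta^2$ and the constant of Lemma
\ref{lem:product} for $\varepsilon/(2C_1)$. As required, it does not depend
on $\eta$. For small $\eta$ that lemma applies. It gives an index $\mu$ and a
non-zero $R\in K[X_\mu]$ with
\[
  R(\xi_\mu)=0,\qquad\deg R\le C_0,\qquad
  h(R)\le C\eta D/d_\mu\le C\eta A_\mu.
\]
Since $C\eta\le\eta^{1/2}$, this contradicts (d). Proposition
\ref{prop:field} is proved.\qed

\section{Proof of the main theorem}

We prove a more general statement, which will also serve for groups of higher
rank. The place $v$ is fixed as in Section \ref{sec:blocks}.

\begin{prop}\label{prop:closed}
  Let $\Lambda\subset\UU$ be a divisible group containing $\Qb^*$. Suppose
  that for every $u\in\Lambda\setminus\Qb^*$ either $u$ or $u^{-1}$ is
  contracting. Then $F=\Qb(\Lambda)$ is algebraically closed in $\KK$.
\end{prop}

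\begin{proof}
  Let $\Oc$ be the valuation ring of finite elements of $\ns\Qb$, and let
  $R=F\cap\Oc$, with maximal ideal $\mf$. Write a non-zero element of
  $\Qb[\Lambda]$ as a sum of elements of $\Lambda$ which are distinct modulo
  $\Qb^*$, and factor out the largest. This puts it in the form
  $u(1+P(x))$, where $u\in\Lambda$, $x$ is a tuple of contracting elements
  of $\Lambda$, and $P$ is a polynomial over $\Qb$ with $P(0)=0$.

  It follows that $R$ has value group $\Lambda/\Qb^*$, which is divisible,
  and residue field $\Qb$. It also follows that every element of $R$ has the
  form $P_1(x)/P_2(x)$ with $P_2(0)\ne0$, and lies in $\mf$ exactly when
  $P_1(0)=0$.

  By (H1) and (H3) we may embed $R^h$ in $\Oc$, and its fraction field is
  the algebraic closure of $F$ in $\ns\Qb$. Let $\alpha\in\KK$ be algebraic
  over $F$. By (H2), $\alpha\in F(y)$, where $y$ is an infinitesimal root of
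  some $g\in R[Y]$ with $g(0)\in\mf$ and $g'(0)\notin\mf$. Clearing
  denominators, we obtain contracting elements $x_1,\dots,x_l\in\Lambda$ and
  a polynomial $f\in\Qb[t_1,\dots,t_l,Y]$ with
  \[
    f(x,y)=0,\qquad f(0,0)=0\ne\partial_Yf(0,0).
  \]
  Corollary \ref{cor:disjoint} now gives $\alpha\in F(y)\cap\KK=F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
  By Kronecker's theorem there is a place $v$ with $|b|_v\ne1$. The group
  $\Lambda=\Qb^*\cdot b^{\ns\Z}$ is divisible, because $\ns\Z=n\,\ns\Z+\Z$
  for every $n\ge1$. It satisfies the hypothesis of Proposition
  \ref{prop:closed}, because $h(b^a)=|a|h(b)$ and
  $\log|b^a|_v=a\log|b|_v$.

  So an element $\alpha\in\ns K$ which is algebraic over $K(b^{\ns\Z})$ lies
  in $K'(b^{\ns\Z})$ for some finite extension $K'$ of $K$. A basis of
  $K'/K$ containing $1$ remains linearly independent over $\ns K$. Expanding
  $\alpha$ in this basis, we conclude that $\alpha\in K(b^{\ns\Z})$.
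\end{proof}

\section{Proofs of the other statements}

We begin with the corollary on integral points.

\begin{proof}[Proof of Corollary \ref{cor:LV}]
  The set $\pi(\Sigma)$ lies in finitely many cosets of $(\Oc_S^*)^l$. After
  translating $\pi$, we may assume that it lies in $(\Oc_S^*)^l$. If
  $\Oc_S^*$ is finite, so is $\Sigma$. Otherwise Theorem \ref{thm:cover}
  applies with $\Gamma=\Oc_S^*$. The constant maps $\psi$ contribute finitely
  many points. A non-constant $\psi$ is non-constant on some one-parameter
  coset through any given point, which gives the first assertion.

  If $\Sigma$ is dense, then some $\psi$ is dominant. Up to a translation,
  $\pi\circ\psi$ is then a surjective homomorphism of tori. So it is the
  composition of a projection $\Gm^{l}\times\Gm^{s-l}\to\Gm^l$ with an
  isogeny. The field $\Qb(W)$ is algebraic over that of the target, hence it
  lies in the unramified extension given by this isogeny. As $W$ is normal,
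  $\pi$ is unramified.
\end{proof}

Next we turn to irreducibility. We write $t=(t_1,\dots,t_l)$, and
$\Qb(t^{1/\infty})$ for the field generated by all roots of the $t_i$.

\begin{proof}[Proof of Theorems \ref{thm:dominant} and \ref{thm:hilbert}]
  Recall that (PB) makes $f$ irreducible over $\Qb(t^{1/\infty})$ (cf.\
  \cite[Prop.\ 2.1]{Z10}). Indeed, the field generated by a root of $f$
  meets $\Qb(t^{1/\infty})$ in a Kummer extension of $\Qb(t)$ of degree
  dividing $e$. This extension lies in $\Qb(t^{1/e})$, so it is trivial by
  (PB).

  Suppose that Theorem \ref{thm:dominant} fails. By compactness there is
  $x\in(\ns{\Oc_S^*})^l$ such that $f(x,y)$ is not irreducible over $\ns K$,
  while $\bigl|\log|x^k|_v\bigr|-\varepsilon(k)h(x^k)$ is positive infinite
  for every $k\ne0$. Thus $x^k$ or $x^{-k}$ is contracting. In particular
  the $x_i$ are algebraically independent, and Proposition
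  \ref{prop:closed} applies to the group generated by $\Qb^*$ and all roots
  of the $x_i$. So $f(x,y)$ is irreducible over $\Qb(x^{1/\infty})$, which
  is algebraically closed in $\KK$. It is therefore irreducible over $\KK$,
  a contradiction.

  For Theorem \ref{thm:hilbert}, choose $S$ with $b\in\Oc_S^*$ and $v\in S$
  with $|b|_v\ne1$, and take
  $\varepsilon(k)=\bigl|\log|b|_v\bigr|/(2h(b))$. For $x_i=b^{a_i}$, the
  inequality of Theorem \ref{thm:dominant} bounds the integer
  $k_1a_1+\dots+k_la_l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
  After enlarging $K$ and translating $y$, we may assume that the simple
  root is $0$. Let $e=\deg_yf$, and let $\vartheta(t)\in\Qb[[t]]$ be the
  root of $f$ vanishing at the origin. The minimal polynomial of
  $\vartheta(t_1^n,\dots,t_l^n)$ over $\Qb(t)$ is invariant under
  multiplication of the $t_i$ by $n$-th roots of unity. Hence its
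  coefficients lie in $\Qb(t_1^n,\dots,t_l^n)$, and it has degree $e$. This
  shows that $f$ is irreducible over $\Qb(t^{1/\infty})$.

  Suppose that the theorem fails. By compactness there is
  $x\in(\ns{\Oc_S^*})^l$ satisfying the stated inequalities, such that
  $f(x,y)$ is reducible over $\ns K$ and $x^k\notin\Qb$ for all $k\ne0$. The
  $x_i$ are then contracting, and they are algebraically independent by
  Lemma \ref{lem:evertse}. So the infinitesimal root of $f(x,y)$ has degree
  $e$ over $F=\Qb(x^{1/\infty})$. By Corollary \ref{cor:disjoint} it has
  degree $e$ over $\KK$, a contradiction.
\end{proof}

It remains to treat linear recurrences.

\begin{proof}[Proof of Theorem \ref{thm:rec}]
  We may assume that all $c_i\ne0$. After discarding finitely many terms and
  splitting $\N$ into residue classes, we may write
  $u_n=\sum_{j\ge1}P_j(n)\alpha_j^n$, with non-zero polynomials $P_j$ and
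  $\alpha_j\in\Qb^*$. We may also arrange that no quotient
  $\alpha_j/\alpha_{j'}$ with $j\ne j'$ is a root of unity, and that any
  $\alpha_j$ having a positive power in $b^\Z$ lies in $b^\Z$. By
  compactness, it suffices to show that every infinite $n$ for which
  \eqref{eq:rec} is solvable over $\ns\N$ lies in $\ns Y$, for some set $Y$
  of solutions having the stated form.

  Split the equation into minimal vanishing subsums. By Lemma
  \ref{lem:evertse}, two exponentials in the same subsum have a quotient of
  height $O(\log n)$. So a subsum involves at most one $\alpha_j^n$, and
  each $j$ gives an equation
  $P_j(n)\alpha_j^n=\sum_{i\in I_j}c_ib^{a_i}$ with $I_j\ne\emptyset$. As
  $h(\alpha_j^nb^{-a_i})=o(n)$ for $i\in I_j$, the numbers $\alpha_j$ and
  $b$ are multiplicatively dependent. Thus $\alpha_j=b^{k_j}$ and
  $a_i=k_jn+a_i'$ with $a_i'=O(\log n)$. This forces $k_j\ge0$. All the
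  $\alpha_j$ being rational, so are the coefficients of the $P_j$.

  Let $I_0$ be the set of the remaining indices. Put $P_0=0$, $k_0=0$, and
  $a_i'=a_i$ for $i\in I_0$. We arrive at the system
  \begin{equation}\label{eq:system}
    P_j(n)=\sum_{i\in I_j}c_ib^{a_i'}\qquad(j\ge0).
  \end{equation}
  No $a_i'$ is negative infinite. Otherwise, consider the terms of the same
  subsum whose exponents are at finite distance from the smallest one. By
  minimality their sum is non-zero. Then $P_j(n)$ would have negative
  infinite order at a prime dividing $b$, which is impossible. So there is
  $N\in\N$ such that, for $i\in I_j$,
  \begin{equation}\label{eq:ineq}
    a_i'\ge-N\ \text{ if }k_j>0,\qquad a_i'\ge0\ \text{ if }k_j=0.
  \end{equation}

  Conversely, any solution of \eqref{eq:system} and \eqref{eq:ineq} in
  integers with $n\ge N$ gives a solution of \eqref{eq:rec}. If all the
  $P_j$ are constant, these conditions do not involve $n$, and they have a
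  standard solution by transfer. We then take $Y=\{n:n\ge N\}$. Otherwise
  \eqref{eq:system} defines a variety which is finite over $\Gm^l$. By
  Theorem \ref{thm:cover}, its solutions form finitely many families
  $n=g(b^{m_1},\dots,b^{m_s})$, in each of which the $a_i'$ are affine
  functions of $m_1,\dots,m_s$ with integer coefficients. Our solution
  belongs to one of these families. There the inequalities \eqref{eq:ineq}
  define the set $\mathcal C$, and we take $\mathcal P=\{n:n\ge N\}$.
\end{proof}

\end{document}
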